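\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbf{R}}
\newcommand{\bX}{\boldsymbol{X}}
\newcommand{\bZ}{\boldsymbol{Z}}
\newcommand{\bP}{\boldsymbol{P}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\im}{im}

\title[Infinite genus surfaces with prescribed dynamics]
{Infinite genus surfaces with prescribed dynamics in almost every direction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that any measurable family of aperiodic flows, indexed by directions, is realized in almost every direction by a single complete translation surface homeomorphic to the Loch Ness monster. The area can be finite. In particular the Kerckhoff-Masur-Smillie theorem fails for complete translation surfaces of finite area.
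\end{abstract}
\maketitle

\section{introduction}

Unfolding a rational polygon produces a closed translation surface. On such a surface the straight-line flow in a typical direction is tightly constrained:

\begin{lemma}\cite{KMS}, \cite{K}\label{kms}
On a closed translation surface the straight-line flow is ergodic for the area in almost every direction. In every direction it has zero entropy and is not mixing.
\end{lemma}

Valdez \cite{V} proved that an irrational polygon unfolds instead to the Loch Ness monster, and this surface has become a basic setting for the theory of infinite translation surfaces \cite{DHV}. It is natural to ask what remains of Lemma \ref{kms} there, above all when the area is finite and the singularities are ordinary cone points. We show that nothing remains, and we determine exactly which dynamics can occur:

\begin{theo}\label{teo}
Let $(Z,\nu)$ be a standard $\sigma$-finite measure space of total mass $1$ or $\infty$, and let $(F^\theta)_{0<\theta<\pi}$ be a measurable family of aperiodic measure preserving flows on $Z$. Then there is a complete translation surface $X$ of area $\nu(Z)$, homeomorphic to the Loch Ness monster, such that for almost every $\theta$ the straight-line flow of $X$ in direction $\theta$ is isomorphic to $F^\theta$.

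Moreover, if $Y$ is any closed translation surface of area less than $\nu(Z)$, one can obtain $X$ by attaching a surface to $Y$ along an arbitrarily short slit.
\end{theo}

Aperiodicity, defined in Section \ref{gen}, is necessary. Indeed, on any translation surface orbits have zero area, and closed orbits occur in only countably many directions because the fundamental group is countable. Particular families give the following.

\begin{coro}\label{cor}
Each of these behaviours occurs, for almost every $\theta$, on some complete Loch Ness monster of area one:
\begin{enumerate}
\item the flow is not ergodic, and no ergodic component has positive area;
\item the flow is ergodic if and only if $\theta$ belongs to a prescribed measurable set $\Theta$;
\item the flow is Bernoulli, hence mixing, with prescribed entropy in $(0,\infty]$.
\end{enumerate}
There is also a complete Loch Ness monster of infinite area whose flow is conservative and ergodic for almost every $\theta\in\Theta$, and totally dissipative for almost every $\theta\notin\Theta$.
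\end{coro}

The closest earlier result is due to Lindsey and Trevi\~no \cite{LT}. Building on \cite{AOW}, they realized every ergodic aperiodic flow of finite entropy in \emph{one} direction of a surface of finite area. The difficulty in Theorem \ref{teo} is that a piece of surface designed for one direction is seen by all the others. In infinite area, Fr\k{a}czek and Ulcigrai \cite{FU} found surfaces that are non-ergodic in almost every direction. In finite area there are ergodicity criteria \cite{T}, and examples that are non-ergodic in special directions \cite{HT}. We know of no earlier surface of finite area, with flows defined almost everywhere, whose non-ergodic directions have positive measure.

Our main tool is a Kakeya-type set of slits that is visible only from a prescribed interval of directions. Its starting point is Keich's form \cite{Ke} of the Perron tree. The idea of prescribing the projections of a set goes back to Davies \cite{D} and Falconer \cite{F}; what we need in addition is that lines cross the set exactly once. Lemma \ref{scat} is in the spirit of the approximation of reflection laws by rough mirrors \cite{ABS}, \cite{Pl}, and the final limit is a cutting and stacking argument with successive corrections.

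The surfaces we build are not unfoldings of finite polygons, and we do not decide whether the surfaces of \cite{V} are recurrent or ergodic. Theorem \ref{teo} shows that their topological type has no bearing on that question.

Section \ref{gen} fixes the language of translation surfaces, flows and slit systems. Section \ref{proof} contains the proof of Theorem \ref{teo}.

\section{generalities}\label{gen}

\subsection{Translation surfaces and the Loch Ness monster}
A \emph{translation surface} is a connected surface with an atlas whose transition maps are translations, defined off a discrete set of cone points with angles in $2\pi\mathbf{N}$. It is \emph{complete} if its flat metric is complete. Its straight-line flows are then defined for all time outside a null set. On a closed translation surface the flow is minimal in all but countably many directions \cite{MT}.

\begin{definition}
The \emph{Loch Ness monster} is the orientable surface with infinite genus and one end. It is unique up to homeomorphism \cite{R}.
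\end{definition}

We label the direction $\theta\in(0,\pi)$ by its \emph{slope} $u=\cot\theta$, and write $dm=du/\pi(1+u^2)$ for the image of $d\theta/\pi$. We let $\varphi^u$ be the flow with velocity $(u,1)$. It is the unit speed flow with time rescaled by a constant. We rescale $F^\theta$ by the same constant and call the result $F^u$. The flow $\varphi^u$ preserves the length $dx$ of horizontal transversals, which we call \emph{flux}, and in a flow box the area is $dx\,dt$.

\subsection{Flows and cells}
\begin{definition}
The family $(F^u)$ is \emph{measurable} if $(u,t,z)\mapsto F^u_tz$ is Borel. A flow is \emph{aperiodic} if its periodic points form a null set and each orbit is a null set. Two flows are \emph{isomorphic} if some isomorphism of measure spaces conjugates their time $t$ maps almost everywhere, for every $t$.
\end{definition}

Put $\bZ=\R\times Z$, with the measure $m\times\nu$, again denoted by $\nu$, and the flow $F_t(u,z)=(u,F_t^uz)$. We delete its periodic points. Then, for each $H\geq4$, there is a Borel set $B\subset\bZ$ that meets every orbit at a bi-infinite sequence of times whose consecutive differences lie in $[H,2H]$; see \cite{S}. We call $B$ an \emph{$H$-section}. Let $h(z)$ be the return time of $z\in B$.

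\begin{definition}
The \emph{cell} of $z\in B$ is $\{F_tz\mid 0\leq t<h(z)\}$. Its \emph{column} is the part $1\leq t<h(z)-2$.
\end{definition}

Over the slope $u$, the invariant measure has the form $d\beta_u(z)\,dt$. The measure $\beta_u$, also called \emph{flux}, is $\sigma$-finite and has no atoms.\\

\emph{Remark}. We shall choose, for each $u$, subsets of prescribed measure of non-atomic spaces, and measure preserving injections of one such set into another of no smaller measure. These choices can be made measurably in $u$: embed the spaces in $\R$ and use distribution functions. We do so without further comment, and we ignore null sets.

\subsection{Slit systems and scattering data}
Let $T$ be a square torus of area $a$.

\begin{definition}
A \emph{slit system} $\Sigma$ in $T$ is a finite family of disjoint closed horizontal segments, together with a length preserving permutation $\pi$ of the family.
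\end{definition}

Cut $T$ along the slits, and glue the lower bank of each slit $s$ to the upper bank of $\pi(s)$. We get a closed translation surface $T(\Sigma)$, equal to $T$ as a measure space. A trajectory that hits $s$ continues from the corresponding point of $\pi(s)$.

Let $\sigma\subset T$ be a finite union of disjoint closed horizontal segments, disjoint from the slits. The \emph{scattering data} of $\Sigma$ are the first return map $S^\Sigma_u:\sigma\to\sigma$ of $\varphi^u$ on $T(\Sigma)$ and the return time $\tau^\Sigma_u$.

\begin{definition}
\emph{Admissible data} $(S,\tau)$ consist of flux preserving bijections $S_u:\sigma\to\sigma$ and functions $\tau_u:\sigma\to[0,\infty)$, jointly measurable in $(u,x)$, such that $\int_\sigma\tau_u\,dx\leq a$ for every $u$.
\end{definition}

\section{Proof of theorem 1}\label{proof}

We first build obstacles that are seen only from prescribed directions. We use them to show that all admissible data can be approximated by slit systems. Then we join infinitely many tori in a chain, and choose the slit system of each torus so that it concatenates the orbit segments of the preceding part in the order dictated by $F$. The errors made in one torus are repaired in the next. The induction has two cases: (A) $\nu(Z)=1$ and (B) $\nu(Z)=\infty$.\\

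\textbf{Obstacles seen from prescribed directions}. We give the line $\{(x+uy,y)\mid y\in\R\}$ the coordinates $(u,x)$.

\begin{lemma}\label{kakeya}
Let $I\subset J$ be bounded intervals, $s$ a horizontal segment in the plane, and $\epsilon>0$. There is a finite union $K$ of disjoint closed horizontal segments, contained in the $\epsilon$-neighborhood of $s$, with the following property. Outside a subset of $J\times\R$ of Lebesgue measure less than $\epsilon$, the line $(u,x)$ meets $K$ exactly once if $u\in I$ and the line meets $s$, and misses $K$ otherwise.
\end{lemma}

\begin{proof}
We may assume $s=[0,1]\times\{0\}$. The lines meeting $[p,q]\times\{y\}$ form the \emph{strip} $p\leq x+uy\leq q$ of the $(u,x)$-plane, of \emph{width} $q-p$. Strips correspond bijectively to horizontal segments, and they are preserved by the affine maps that permute the lines $u=\mathrm{const}$. Fix $0<\kappa<1$.

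\emph{Step 1: compression on one side.} Let $M>2$ and $n\geq1$. Put
$$
u_j=M-\frac{j}{n}(M-1-\kappa),\qquad f_j(u)=\frac{u_j-u}{u_j+1},\qquad w=2^{-n}\kappa/4,
$$
and consider the $2^n$ strips
$$
0\leq x-\sum_{j=1}^n\omega_j2^{-j}f_j(u)\leq w,\qquad\omega\in\{0,1\}^n.
$$
Their total width is $\kappa/4$, and over $|u|\leq M$ they lie in $|x|\leq M+1$.

For $|u|\leq1$ we have $1\geq f_1\geq\dots\geq f_n>\kappa/4$. If $\omega$ and $\omega'$ first differ at the index $k$, the two sums differ by at least
$$
2^{-k}f_k-\sum_{j>k}2^{-j}f_j\geq2^{-n}f_k>w.
$$
So over $[-1,1]$ the strips are disjoint, and they lie in $Q=[-1,1]\times[0,1]$.

For $u\in[u_k,u_{k-1}]$ and $j>k$ we have $|f_j(u)|\leq(j-k+1)M/n$. Fixing $\omega_1,\dots,\omega_k$, we cover the section of the strips over $u$ by $2^k$ intervals of length $3\cdot2^{-k}M/n+w$. Thus the union of the strips over $[1+\kappa,M]$ has area at most
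$$
\sum_{k=1}^n\frac Mn\Big(\frac{3M}n+2^{k-n}\Big)\leq\frac{5M^2}n.
$$

\emph{Step 2: compression on both sides.} Replace each strip $0\leq x-f(u)\leq w$ of Step 1 by the image of the whole family under $(u,x)\mapsto(-u,f(-u)+wx)$. The new strips have total width $c=\kappa^2/16$. Over $[-1,1]$ they are disjoint and lie in $Q$; we call these parts their \emph{cores}. The cores have area $2c$.

Over $[-M,-1-\kappa]$ the union of the new strips has area at most $5M^2/n$. Over $[1+\kappa,M]$ each new strip lies in the concentric dilate of its parent by the factor $2M+3$. Dilating intervals about their centers multiplies the length of their union by at most the dilation factor, so this part has area at most $(2M+3)5M^2/n$. Over $1\leq|u|\leq1+\kappa$ the area is at most $2\kappa c$.

Take $n$ large. Then the union of the strips over $1\leq|u|\leq M$ has area at most $2\kappa$ times that of the cores. The cores fill the proportion $c$ of $Q$, and $c$ does not depend on $M$.

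\emph{Step 3: exhaustion.} Let $G=I\times[0,1]$. Suppose we have finitely many strips with disjoint cores in $G$; at the start we have none. Fill at least half of the remaining part of $G$ with finitely many disjoint rectangles parallel to the axes. Map $Q$ affinely onto each rectangle and transport the strips of Step 2, with $M$ so large that the image of $[-M,M]$ contains $J$. The area not covered by cores is multiplied by at most $1-c/2$. After finitely many rounds it is less than $\kappa$.

The parts of the strips that lie over $J$ and outside their own cores have a union of area at most $2\kappa|I|$. So, outside a subset of $J\times\R$ of area $\kappa+2\kappa|I|$, the number of strips containing a point equals the indicator function of $G$. Choose $\kappa$ so that this area is less than $\epsilon$, and let $K_0$ be the corresponding family of segments.

\emph{Step 4: localization.} Replace $K_0$ by the $N$ families $N^{-1}K_0+(i/N,0)$, $0\leq i<N$. Each has an exceptional set $N$ times smaller, so the total is still less than $\epsilon$. For large $N$ all the segments are within $\epsilon$ of $s$. A small change of their heights makes them disjoint and preserves the estimate.
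\end{proof}

\textbf{All admissible data can be approximated}.

\begin{lemma}\label{scat}
For any admissible data $(S,\tau)$ there are slit systems $\Sigma^{(n)}$ in $T\setminus\sigma$ whose scattering data converge to $(S,\tau)$ in measure on $(\R\times\sigma,m\times dx)$.
\end{lemma}

\begin{proof}
Fix $\epsilon>0$, and put
$$
\rho_u(\Sigma)=\int_\sigma\min\big(1,\operatorname{dist}(S^\Sigma_u,S_u)+|\tau^\Sigma_u-\tau_u|\big)\,dx.
$$

\emph{Step 1: one slope.} Fix $u$. Approximate $\tau_u$ in measure by a continuous function $\tau'\geq0$ with $\int\tau'<a$. For small $w>0$ there are disjoint closed intervals $I_1,\dots,I_N\subset\sigma$ of length $w$ that nearly fill $\sigma$, and a permutation $p$, such that the map translating each $I_i$ to $I_{p(i)}$ is close to $S_u$ in measure. This is the weak approximation theorem \cite{H}. Let $\tau_i$ be a value of $\tau'$ on $I_i$.

Choose disjoint closed parallelograms in $T$, with sides $(w,0)$ and $w(u,1)$, at distance more than $w$ from $\sigma$, whose total area tends to $a$ as $w\to0$. For small $w$ there are enough of them to assign $\lfloor\tau_i/w\rfloor$ parallelograms to each index $i$, none being used twice.

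Take as slits the horizontal sides of these parallelograms and the segments $I_i\pm w^2(u,1)$. Send $I_i+w^2(u,1)$ to the bottom of the first parallelogram of index $i$. Send the top of each parallelogram to the bottom of the next one, and the top of the last one to $I_{p(i)}-w^2(u,1)$. If there is no parallelogram of index $i$, send $I_i+w^2(u,1)$ directly there. Extend this injection to a permutation of all the slits.

The resulting system $\Sigma$ carries $I_i$ to $I_{p(i)}$ in time $\tau_i+O(w)$. So we can achieve $\rho_u(\Sigma)<\epsilon$. This estimate survives a small change of $u$ in $(S_u^\Sigma,\tau_u^\Sigma)$, and a small vertical translation of all the slits, because most of each $I_i$ then follows the same route.

\emph{Step 2: finitely many slopes.} By Lusin's theorem, $u\mapsto(S_u,\tau_u)$ is continuous, for convergence in measure, on a compact set $U$ with $m(U)>1-\epsilon$. By Step 1 and compactness, $U$ is covered by disjoint bounded intervals $J_1,\dots,J_r$ for which there are systems $\Sigma_i$ with $\rho_u(\Sigma_i)<2\epsilon$ on $U\cap J_i$. We may assume that slits of different systems lie at different heights. Let $J$ be a bounded interval containing all the $J_i$.

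\emph{Step 3: superposition.} Surround each slit of each system by a small rectangular box, so that the boxes are disjoint from each other and from $\sigma$. The slits of $\Sigma_i$ are translates of one segment, and we take their boxes congruent. We make the boxes so flat that any line with slope in $J$ that passes close enough to a slit crosses its box from bottom to top.

Apply Lemma \ref{kakeya} to a slit of $\Sigma_i$, with $I=J_i$ and a very small tolerance, to get a set $K_i$. Replace every slit of $\Sigma_i$ by the corresponding translate of $K_i$, and permute these translates as $\Sigma_i$ permutes its slits. Doing this for all $i$ gives one slit system $\Sigma$. Call a line through a box \emph{bad} if it belongs to the exceptional set of Lemma \ref{kakeya} for that box.

Let $u\in J_i$, and follow a line that is not bad through a box. If the line does not meet a slit of $\Sigma_i$ there, it misses the obstacle, and both $\Sigma_i$ and $\Sigma$ let it pass. If it meets the slit $s$ of $\Sigma_i$, it meets the copy of $K_i$ once. It then jumps by the vector that takes $s$ to $\pi(s)$, and it does not meet the new copy of $K_i$ again. In both cases it leaves the boxes at the same place and time under $\Sigma$ as under $\Sigma_i$.

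So the scattering data of $\Sigma$ and $\Sigma_i$ agree at $x\in\sigma$ unless the $\Sigma_i$-trajectory of $x$ enters a box along a bad line before it returns to $\sigma$. These trajectories are disjoint and preserve flux. Hence the set of such $x$ has length at most the total flux of the bad lines of slope $u$. The integral of this flux over $u\in J$ is as small as we wish. We can therefore make $\int\rho_u(\Sigma)\,dm<(3+|\sigma|)\epsilon$.
\end{proof}

\textbf{The surface $X$}. Let $T_0=Y$, with a short horizontal slit $\sigma_0^+$ of length $\ell_0$ avoiding the cone points. For $k\geq1$, let $T_k$ be a square torus of area $a_k$ with two horizontal segments $\sigma_k^-$ and $\sigma_k^+$, at different heights, of lengths $\ell_{k-1}$ and $\ell_k$. Put $\sigma_k=\sigma_k^-\cup\sigma_k^+$, and reglue $T_k$ by a slit system $\Sigma_k$ disjoint from $\sigma_k$. The numbers $a_k,\ell_k$ and the systems $\Sigma_k$ will be chosen below.

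Cut along all the $\sigma_k^\pm$. The \emph{neck} $N_k$ consists of two copies of the cylinder $(\R/\ell_k\mathbf{Z})\times[0,1]$. Glue the bottom of the first cylinder to the lower bank of $\sigma_k^+$, and its top to the upper bank of $\sigma_{k+1}^-$. Glue the bottom of the second to the lower bank of $\sigma_{k+1}^-$, and its top to the upper bank of $\sigma_k^+$. The result is a translation surface $X$. Put
$$
P_k=T_0\cup N_0\cup\dots\cup T_{k-1}\cup N_{k-1}.
$$

A \emph{$k$-excursion} is an orbit segment that starts at a point $x$ of the lower bank of $\sigma_k^-$, runs in $P_k$, and ends on the upper bank of $\sigma_k^-$. We write $L(x)\geq2$ for its duration, $R(x)$ for its endpoint, and $e(x,t)$ for its position at time $t$. The $k$-excursions depend only on $P_k$.

\begin{lemma}\label{topo}
The surface $X$ is complete and homeomorphic to the Loch Ness monster. For almost every $u$, the $k$-excursions fill $P_k$, and $R$ is a flux preserving bijection of $\sigma_k^-$.
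\end{lemma}

\begin{proof}
Each $P_k$ is compact, and a path from $T_0$ to $X\setminus P_k$ crosses $k$ cylinders of height one. So closed bounded sets are compact, and every compact set lies in some $P_k$. Each $X\setminus P_k$ is connected, so $X$ has one end. For $k\geq1$, the complement of the slits in $T_k$ contains two simple closed curves that cross once, so the genus is infinite.

Gluing the two free boundary circles of $P_k$ to each other gives a closed translation surface. Its flow is minimal for almost every $u$, and the last assertion follows.
\end{proof}

\textbf{Copying excursions into $F$}. Put $\bX=\R\times X$ and $\bP_k=\R\times P_k$. Let $\lambda$ be the product of $m$ and the area, and let $\varphi_t(u,p)=(u,\varphi^u_tp)$.

\begin{definition}
A \emph{copy of level $k$} is a measure preserving injection $\psi$, from a measurable union of $k$-excursions in $\bP_k$ into $\bZ$, that preserves $u$ and satisfies $\psi(e(x,t))=F_t\psi(e(x,0))$ for $0\leq t<L(x)$. The image of an excursion is a \emph{block}.
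\end{definition}

We write $\psi A$ for $\psi(A\cap\dom\psi)$. The empty map is a copy.

\begin{lemma}\label{glue}
Suppose $P_k$, $a_k$ and $\ell_k$ are given. Let $\tilde\psi$ be a copy of level $k$. Let $\mathcal C$ be a measurable family of cells of an $H$-section such that every block lies in a column of $\mathcal C$. Assume that, for every $u$,
\begin{enumerate}
\item[(a)] the flux of $\mathcal C$ is at most $\ell_k$;
\item[(b)] the part of the columns of $\mathcal C$ not covered by blocks has measure at most $a_k$.
\end{enumerate}
Then there are slit systems $\Sigma^{(n)}$ in $T_k$, and for $\Sigma_k=\Sigma^{(n)}$ copies $\psi^{(n)}$ of level $k+1$, with two properties. First, $\nu(\psi^{(n)}A\,\triangle\,\tilde\psi A)\to0$ for each measurable $A\subset\dom\tilde\psi$. Second, the part of the columns of $\mathcal C$ outside $\im\psi^{(n)}$ has measure tending to zero.
\end{lemma}

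\begin{proof}
We define admissible data on $\sigma_k$. By (a) there is, for each $u$, a flux preserving injection $c$ from the base points of $\mathcal C$ into $\sigma_k^+$.

The column of $z$ contains $r=r(z)\leq H$ blocks. Let them start at the times $t_1<\dots<t_r$, and let them be the images of the excursions of $x_1,\dots,x_r\in\sigma_k^-$. Extend $R$ by the identity and $L$ by $0$ on $\sigma_k^+$. Put $x_0=x_{r+1}=c(z)$, $t_0=1$ and $t_{r+1}=h(z)-2$. For $0\leq i\leq r$ define
$$
S(Rx_i)=x_{i+1},\qquad\tau(Rx_i)=t_{i+1}-t_i-L(x_i).
$$
The correspondence $x_i\leftrightarrow(z,i)$, $1\leq i\leq r$, takes $dx$ to the product of $\beta_u$ and counting measure, since $\tilde\psi$ preserves measure. So $S$ is a flux preserving injection on its domain. Extend it to a bijection of $\sigma_k$, with $\tau=0$ on the added part. By (b) these data are admissible.

Let $\Sigma^{(n)}$ be given by Lemma \ref{scat}, with scattering data $(S_n,\tau_n)$. Follow the $(k+1)$-excursion that enters $T_k$ through $c(z)$ at time $1$. As long as it stays in $P_k\cup T_k$, it leaves $T_k$ successively through the points
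$$
x_i^n=(S_nR)^i(c(z)),
$$
at times $t_i^n$ that are sums of values of $\tau_n$ and $L$.

All these maps preserve flux. By Lusin's theorem, $f\circ(S_nR)^i\to f\circ(SR)^i$ in measure for each $i$ and each measurable function $f$ on $\R\times\sigma_k$. Hence $x_i^n\to x_i$, $L(x_i^n)\to L(x_i)$ and $t_i^n\to t_i$ in measure, for $1\leq i\leq r+1$. In particular, outside a set of $z$ whose measure tends to zero, the excursion makes exactly $r$ $k$-excursions and then leaves through $\sigma_k^+$, at a time $t^n_{r+1}\leq h(z)-1$. After crossing the neck it has total duration at most $h(z)$.

For such $z$, let $\psi^{(n)}$ send the position of the excursion at time $t$ to $F_tz$. The image lies in the cell of $z$, and $c$ preserves flux, so $\psi^{(n)}$ is a copy of level $k+1$. Since $t_{r+1}^n\to h(z)-2$, it has the second property.

The measure preserving injection $\gamma_n=(\psi^{(n)})^{-1}\circ\tilde\psi$ is defined on $\dom\tilde\psi$ minus a set whose measure tends to zero. Outside another such set it is given by
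$$
\gamma_n\big(e(x_i,t)\big)=e(x_i^n,\,t+t_i-t_i^n).
$$
So it converges in measure to the identity in the coordinates $(u,x,t)$. It follows that $\lambda(\gamma_nA\,\triangle\,A)\to0$ for $A\subset\dom\tilde\psi$, which gives the first property.
\end{proof}

Fix an increasing sequence of sets $\bZ_j$ of finite measure with union $\bZ$. Fix also sets $G_i'\subset\bZ_i$ and $G_i\subset\bP_i$ that are dense among the sets of finite measure of $\bZ$ and of $\bX$. The $G_i$ can be listed as the pieces of $X$ are built.

\begin{lemma}\label{limit}
Let $\psi_k$ be a copy of level $k$ and $E_k\subset\dom\psi_k$, for $k\geq1$. Assume that
\begin{enumerate}
\item[(i)] $\sum_k\big(\lambda(\bP_j\setminus E_k)+\nu(\bZ_j\setminus\psi_kE_k)\big)<\infty$ for every $j$;
\item[(ii)] $\nu(\psi_{k+1}A\,\triangle\,\psi_kA)\leq2^{-k}$ whenever $A=E_k\cap G_i$ or $A=E_k\cap\psi_k^{-1}G_i'$ with $i\leq k$.
\end{enumerate}
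Then $\varphi^u$ is isomorphic to $F^u$ for almost every $u$.
\end{lemma}

\begin{proof}
For $k\geq i$, condition (ii) gives
\begin{align*}
\nu(\psi_{k+1}G_i\,\triangle\,\psi_kG_i)&\leq2^{-k}+2\lambda(G_i\setminus E_k),\\
\lambda(\psi_{k+1}^{-1}G_i'\,\triangle\,\psi_k^{-1}G_i')&\leq2^{1-k}+2\nu(G_i'\setminus\psi_kE_k).
\end{align*}
By (i) both bounds are summable in $k$. Let $U_k:L^2(\bZ)\to L^2(\bX)$ be the partial isometry given by $U_kf=f\circ\psi_k$ on $\dom\psi_k$ and $U_kf=0$ elsewhere. Then $U_k$ and $U_k^*$ converge strongly, and by (i) both limits are isometries. So $U=\lim U_k$ is unitary. It takes indicator functions to indicator functions and commutes with multiplication by bounded functions of $u$. Hence it is induced by an isomorphism $\psi:\bX\to\bZ$ that preserves $u$.

An excursion needs one unit of time to cross each neck. So a point of $\bP_j$ is at time distance at least $k-j$ from both ends of its $k$-excursion. For $G\subset\bP_j$ and $k>j+|t|$ we therefore have $\psi_k(\varphi_tG)=F_t(\psi_kG)$. In the limit, $\psi\circ\varphi_t=F_t\circ\psi$ almost everywhere.

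Now disintegrate over $u$. For almost every $u$ we get an isomorphism that conjugates $\varphi^u_t$ to $F^u_t$ for all rational $t$. By continuity of the associated unitary groups, it does so for all $t$.
\end{proof}

We construct $\psi_k$, $E_k$ and $\Sigma_k$ by induction, starting from the empty copy $\psi_1$. At step $k$ we produce $\tilde\psi$ and $\mathcal C$ as in Lemma \ref{glue}, with $\tilde\psi=\psi_k$ on $E_k$. We then take $\Sigma_k=\Sigma^{(n)}$ and $\psi_{k+1}=\psi^{(n)}$ for a large $n$. This ensures (ii), so it remains to arrange (i).\\

\textbf{The induction. Case (A)}. Suppose $\nu(Z)=1$. Choose $\ell_0$ so small that $b_1=1-\operatorname{area}(Y)-2\ell_0$ satisfies $4\ell_0<b_1$. For $k\geq1$ put
$$
b_k=2^{1-k^2}b_1,\qquad\ell_k=2^{-k-3}b_{k+1},\qquad a_k=b_k-b_{k+1}-2\ell_k.
$$
Then $a_k\geq b_k/2$, the segments $\sigma_k^\pm$ fit in $T_k$, and $P_k$ has area $1-b_k$. So $X$ has area one. Let $\delta_k(u)$ be the area of the part of $P_k$ on which $\psi_k$ is undefined at slope $u$. We shall obtain
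\begin{equation}\label{defect}
\int\delta_k\,dm\leq2^{-k}b_k\qquad(k\geq2).
\end{equation}

Suppose $\psi_k$ is given. Write $a,b,b',\ell,\delta$ for $a_k,b_k,b_{k+1},\ell_k,\delta_k$, and put $\eta=\ell/4$. Call a $k$-excursion \emph{short} if its duration is at most $\Lambda$. Choose $\Lambda$ so that, outside a set of slopes of measure $\eta$, the excursions that are not short have area at most $\eta$. Over the exceptional slopes, take $\tilde\psi$, $E_k$ and $\mathcal C$ empty. Fix an $H$-section with $H=(2\Lambda+6)/\eta$, and consider any other slope $u$. The \emph{size} of a family of cells will mean its measure in $Z$.

Call a block of $\psi_k$ \emph{good} if it is short and lies in a column. A short block that is not good stays within time $\Lambda+2$ of the section, so these blocks have measure at most $(2\Lambda+4)/H\leq\eta$. The good blocks therefore have measure at least $1-b-\delta-2\eta$. Put
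$$
s=\min\Big(1,\frac{\delta+2b'}{b}\Big).
$$
Let $\mathcal C_1$ be a family of size $1-s$, made of the cells in which good blocks occupy the largest proportion. It contains at least the fraction $1-s$ of the measure of the good blocks. Let $E_k$ be the union of the excursions whose blocks are good and lie in $\mathcal C_1$. At slope $u$,
\begin{equation}\label{kept}
\operatorname{area}(E_k)\geq(1-s)(1-b-\delta-2\eta)\geq1-s-b-\delta-2\eta.
\end{equation}

The remaining short excursions must be placed elsewhere. Their area $v$ satisfies
$$
v\leq1-b\qquad\text{and}\qquad v\leq s(1-b)+\delta+2\eta.
$$
Use the first bound if $s=1$ and the second if $s<1$. In both cases $s-v\geq2b'-2\eta$. Since $b'\geq2\ell+6\eta$, we get
$$
s-b'-2\ell-\eta\geq v+3\eta.
$$
Let $\mathcal C_2$ be a family of cells of size $s-b'-2\ell-\eta$, disjoint from $\mathcal C_1$.

Round the durations of the remaining short excursions up to multiples of $\eta$. Their flux is at most $\ell_{k-1}\leq1$, so this adds at most $\eta$ to their area. Only finitely many rounded durations occur. To each of them devote a subfamily of $\mathcal C_2$, and cut its columns into slots of that duration. This wastes at most $\Lambda+4\leq\eta H$ in each cell. So cells of total size $(v+\eta)/(1-\eta)\leq v+3\eta$ provide enough slots.

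Send the remaining short excursions into their slots by a flux preserving injection, and keep $\psi_k$ on $E_k$. This defines a copy $\tilde\psi$ on all the short excursions.

Put $\mathcal C=\mathcal C_1\cup\mathcal C_2$. Its flux is at most $1/H\leq\ell$. Its size is
$$
1-b'-2\ell-\eta=1-b+a-\eta,
$$
and the blocks of $\tilde\psi$ have measure at least $1-b-\eta$. So (a) and (b) hold, and Lemma \ref{glue} applies.

The columns of $\mathcal C$ have measure at least $1-b'-2\ell-2\eta$, because $3/H\leq\eta$. Take $n$ so large that $\im\psi_{k+1}$ misses at most $\eta$ of the columns in $\bZ$. Allowing for the exceptional slopes, we find
$$
\int\delta_{k+1}\,dm\leq2\ell+4\eta=3\ell\leq2^{-k-1}b_{k+1},
$$
which is (\ref{defect}) at level $k+1$. Finally, for $k\geq2$, (\ref{defect}) and (\ref{kept}) give
$$
\lambda(\bX\setminus E_k)=\nu(\bZ\setminus\psi_kE_k)\leq2^{-k}+\frac{2b_{k+1}}{b_k}+2b_k+3\eta.
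$$
This is summable in $k$, so (i) holds.\\

\textbf{The induction. Case (B)}. Suppose $\nu(Z)=\infty$. Now $a_k$ and $\ell_k$ are chosen at step $k$. Let $\psi_k$ be given, and put $\eta=2^{-k}$.

Choose $\Lambda\geq4$ so that the $k$-excursions of duration more than $\Lambda$ have $\lambda$-measure less than $\eta$, and remove them from the domain of $\psi_k$. Take a $\Lambda$-section. At each slope the blocks have finite flux, and each block meets at most two cells. The total flux of the cells is infinite, so the cells that meet no block have infinite flux. Place in them the excursions of duration at most $\Lambda$ on which $\psi_k$ is undefined. We get a copy $\hat\psi$, defined on all excursions of duration at most $\Lambda$.

The set $W=\im\hat\psi\cup\bZ_k$ has finite measure. Let $B$ be an $H$-section with $H$ large, and consider the points of $W$ within time $\Lambda+2$ of the section $F_tB$. On average over $0\leq t\leq H$, they have measure at most $(2\Lambda+4)\nu(W)/H<\eta$. Replacing $B$ by a suitable $F_tB$, we may assume that they have measure less than $\eta$.

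Choose a family of cells whose union has finite measure and covers all but $\eta$ of $W$. Discard the slopes at which its flux exceeds a number $\ell_k\geq1$, chosen so large that less than $\eta$ of $W$ is lost. Call the resulting family $\mathcal C$. Its columns cover all but $3\eta$ of $W$, and the blocks of $\hat\psi$ that do not lie in them have measure at most $3\eta$.

Let $\tilde\psi$ be the restriction of $\hat\psi$ to the excursions whose blocks lie in these columns, and put $E_k=\dom\tilde\psi\cap\dom\psi_k$. Take $a_k\geq2H\ell_k$, and large enough for $\sigma_k^\pm$ to fit in $T_k$. Then (a) and (b) hold, and
$$
\lambda(\dom\psi_k\setminus E_k)\leq\lambda(\bP_k\setminus\dom\tilde\psi)\leq4\eta.
$$
For large $n$, Lemma \ref{glue} gives
$$
\lambda(\bP_k\setminus\dom\psi_{k+1})\leq5\eta,\qquad\nu(\bZ_k\setminus\im\psi_{k+1})\leq4\eta.
$$
These estimates, at the steps $k-1$ and $k$, bound the $k$-th term of the series in (i) by a constant times $2^{-k}$ when $k>j$. So (i) holds. The area of $X$ is infinite because $a_k\geq1$.

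In both cases, Lemmas \ref{topo} and \ref{limit} complete the proof of Theorem \ref{teo}.\qed\\

\textbf{Proof of Corollary \ref{cor}}. Let $\Phi$ be an ergodic aperiodic flow on a probability space. For (1), let every $F^\theta$ be the product of $\Phi$ with the identity on $[0,1]$. For (2), we may assume that $\Theta$ is Borel; use $\Phi$ on $\Theta$ and this product elsewhere. For (3), use a Bernoulli flow of the given entropy. For the last assertion, use a conservative ergodic aperiodic flow of infinite measure on $\Theta$, and translation along the first factor of $\R\times[0,1]$ elsewhere. In each case the underlying measure spaces can be identified with a single one, and Theorem \ref{teo} applies.\qed

\end{document}
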